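# Exponential bounds for electromagnetic and elastic scattering by bodies with non-smooth interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the time-harmonic Maxwell and Lamé systems in $\mathbb R^3$ with piecewise constant isotropic coefficients, possibly with perfect conductors or traction-free cavities. Nothing is assumed about the signs of the jumps or about trapped rays. We prove that the solution operator at frequency $k$ is bounded by $e^{Ck}$ when the interfaces are convex, of class $C^{1,1}$, or more generally semiconvex. This rate is optimal. For arbitrary Lipschitz interfaces, which may meet one another, we prove the bound $e^{Ck^N}$. The main tool is a Carleman weight that has the interface as a level set and very different slopes on its two sides.

## 1. Introduction and main results

### 1.1 Presentation of the problem

A dielectric body can store a wave for a long time by total internal reflection. A cavity in an elastic solid can do the same with Rayleigh waves [20]. The strength of this trapping is measured by the norm of the time-harmonic solution operator. We ask how fast this norm can grow with the frequency $k$.

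For the scalar equation outside a smooth obstacle, Burq [5] proved that it grows at most like $e^{Ck}$. Bellassoued extended this to smooth penetrable obstacles [4] and to smooth elastic cavities [3]. Some regularity is necessary: for general compact obstacles the growth can be arbitrarily fast [18]. Polynomial bounds hold for Lipschitz obstacles if a small set of frequencies is removed [11].

For Maxwell's equations, the bounds valid at all frequencies concern nontrapping situations. They cover coefficients that increase in the radial direction [7] and, recently, nontrapping perfect conductors [22]. To our knowledge, no bound was known for a general smooth dielectric body, for a general elastic inclusion, or for a non-smooth convex body that traps waves.

The difficulty is to carry smallness across an interface. The available Carleman estimates for this purpose are scalar and need an interface of class at least $C^{1,1}$ [12, 8]. Their proofs flatten the interface and analyse the transmission conditions in phase space.

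We start instead from an idea that Baudouin, Mercado and Osses [2] used for an inverse problem. Their weight is the squared gauge of a convex inclusion, multiplied by one constant inside and by another outside. The interface is then a level set, convexity of the body gives convexity of the weight, and the ratio of the two slopes takes care of the interface terms. Unequal slopes appear earlier in [9], for the heat equation.

In [2] the ratio is dictated by the transmission conditions, and the interface must be $C^3$ with a jump of the right sign. Here we keep the construction and take the ratio very large. The interface terms then need not be computed. They are replaced by qualitative unique continuation at the scale of the wavelength, which applies to systems and to corners.

### 1.2 Scattering problem

Let $\Omega\subset\mathbb R^3$ be a connected Lipschitz open set with bounded, possibly empty, complement. Up to a null set, $\Omega$ is the disjoint union of connected Lipschitz open sets $\Omega_0,\dots,\Omega_J$, called *phases*. The phase $\Omega_0$ contains the exterior of a ball. We study

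$$\mathcal LU+ikM(x)U=F\quad\text{in }\Omega,\tag{1}$$

where $M$ equals a constant matrix $M_j$ in $\Omega_j$, in the following two cases.

* **Maxwell.** Here $U=(E,H)$, $\mathcal LU=(\operatorname{curl}H,-\operatorname{curl}E)$ and $MU=(\varepsilon E,\mu H)$, with positive scalars $\varepsilon,\mu$. On $\partial\Omega$ we impose $E\times\nu=0$.
* **Elasticity.** Here $U=(v,\sigma)$ is velocity and stress, $\mathcal LU=(\operatorname{div}\sigma,\nabla^sv)$ and $MU=(\rho v,\mathsf C^{-1}\sigma)$. The density $\rho$ is positive, $\mathsf C$ is a positive definite isotropic tensor, and $\nabla^s$ is the symmetric gradient. On $\partial\Omega$ we impose $\sigma\nu=0$.

The field $U$ is square integrable on bounded sets. Equation (1) holds in distributions, which includes the transmission conditions, and the boundary conditions hold in the usual weak sense. The symbol $\mathcal L(\xi)$ is real symmetric. The eigenvalues of $M_j^{-1}\mathcal L(\xi)$ are $0,\pm c_1|\xi|,\pm c_2|\xi|$, where $c_1,c_2$ are the wave speeds of the phase. They are equal for Maxwell.

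Fix $R\ge1$ such that $B_R$ contains all the $\partial\Omega_j$ and the support of $F\in L^2$. We call $U$ *outgoing* if it satisfies the Silver–Müller or Kupradze condition. This means that outside $B_R$ it is a sum of solutions $U_c$, one for each speed $c$ of $\Omega_0$, where $U_c$ satisfies the Helmholtz equation and the Sommerfeld condition with wavenumber $k/c$.

Let $\Gamma$ be a closed Lipschitz surface. A *defining function* for $\Gamma$ is a Lipschitz function $g$ near $\Gamma$, with zero set $\Gamma$, such that near each point of $\Gamma$ one has $e\cdot\nabla g\ge c>0$ a.e. for some fixed unit vector $e$. The signed distance is always one.

We call $\Gamma$ *semiconvex* if it has a defining function that is positive on its unbounded side and satisfies $D^2g\ge-C$ in distributions. Every $C^{1,1}$ surface is semiconvex. So is the boundary of every convex body: take $g=\gamma-1$, where $\gamma$ is the gauge of the body with respect to an interior point.

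**Theorem 1.** *There are constants $C$ and $N$, depending only on the phases, the materials and $R$, such that the following holds for all $k\ge1$ and all outgoing solutions of (1).*

*(a) If $\bigcup_j\partial\Omega_j$ is a disjoint union of semiconvex surfaces, then*
$$\|U\|_{L^2(\Omega\cap B_R)}\le e^{Ck}\|F\|_{L^2}.$$

*(b) In general,*
$$\|U\|_{L^2(\Omega\cap B_R)}\le e^{Ck^N}\|F\|_{L^2}.$$

**Remark 1.** The rate in (a) is attained. For a dielectric ball with $\mu$ constant, the fields $E=\nabla u\times x$ reduce (1) to the scalar transmission problem. Its solution operator grows exponentially along a sequence of frequencies when the interior is slower [6]. We do not determine the best $N$ in (b), and we do not treat variable or anisotropic coefficients within a phase.

In the Maxwell case, let $\mathcal A=iM^{-1}\mathcal L$ with its boundary condition. This operator is self-adjoint in $L^2(\Omega,M\,dx)$.

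**Corollary 1.** *Let $U_0\in\operatorname{dom}\mathcal A$ have spectrum in $\{|k|\ge1\}$. Then, for $T\ge2$,*
$$\frac1T\int_0^T\|e^{-it\mathcal A}U_0\|^2_{L^2(\Omega\cap B_R)}\,dt\le\frac{C}{(\log T)^{2/N}}\|\mathcal AU_0\|^2,$$
*with $N=1$ in case (a).*

### 1.3 Estimate across an interface

A *level function* for $\Gamma$ is a Lipschitz function $\psi$ on a collar $\{|\psi|<2r\}$ of $\Gamma$, with $2r\le1$, which has opposite signs on the two sides and satisfies:

1. $|\psi|$ is comparable to $\operatorname{dist}(\cdot,\Gamma)$.
2. Off $\Gamma$, $\psi$ is smooth, $|\nabla\psi|\ge c$, and $|\partial^\alpha\psi|\le C|\psi|^{1-|\alpha|}$ for $1\le|\alpha|\le4$.
3. Off $\Gamma$, $D^2\psi\ge-Cm$, where either $m=1$ or $m=1/|\psi|$.

We write $\|U\|_E$ for the norm in $L^2(E\cap\Omega)$, and $\|U\|_{a,b}$ when $E=\{a<\psi<b\}$.

**Theorem 2.** *Let $\psi$ be a level function with $m=1$ whose collar lies in $\Omega$. Suppose that $M=M_\pm$ on $\{0<\pm\psi<2r\}$. There is $C$ such that, for $k\ge1$ and $\tau\ge Ck$, every solution of (1) satisfies*
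$$\|U\|_{-r/2,\,r}\le e^{C\tau}\big(\|U\|_{r,2r}+\|F\|\big)+e^{-\tau}\|U\|_{-2r,2r}.$$

The weight used in the proof is $|\psi|^{-1}e^{f_\pm(\psi)}$ on the two sides, where

$$f_+'=\frac sh\,e^{\Lambda\psi},\qquad f_-'=\frac Ah\,e^{\Lambda(\psi+1)},\qquad h\asymp\frac1\tau .\tag{2}$$

The constants $\Lambda$ and $A$ are fixed first, and $s$ is then taken much larger.

Section 2 proves Theorem 2. Section 3 deduces Theorem 1 and Corollary 1.

## 2. Proof of the interface estimate

### 2.1 Weight function

We smooth the defining function by Lieberman's construction [13], which preserves a lower bound on the Hessian.

**Proposition 1.** *Every closed Lipschitz surface has a level function with $m=1/|\psi|$, positive on either prescribed side. A semiconvex surface has one with $m=1$, positive on its unbounded side.*

*Proof.* Let $\phi$ be a smooth probability density supported in $B_1$, and let $\epsilon=1/(2\operatorname{Lip}g)$. Set
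$$G(x,t)=\int g(x-\epsilon ty)\phi(y)\,dy .$$
Since $|\partial_tG|\le1/2$, the equation $t=G(x,t)$ has a unique small solution $t=\psi(x)$ for $x$ near $\Gamma$. This solution is Lipschitz, and $|\psi-g|\le|\psi|/2$. Property 1 follows, because $|g|$ is comparable to the distance to $\Gamma$.

For $t\ne0$, the function $G$ is smooth and $|\partial^\alpha G|\le C|t|^{1-|\alpha|}$ for $|\alpha|\ge1$. Implicit differentiation gives the upper bounds in property 2, and also
$$(1-\partial_tG)\nabla\psi=\nabla_xG,\qquad(1-\partial_tG)D^2\psi(\xi,\xi)=D^2G(\tilde\xi,\tilde\xi),$$
where $\tilde\xi=(\xi,\xi\cdot\nabla\psi)$. Locally $e\cdot\nabla_xG\ge c$, so $|\nabla\psi|$ is bounded below. Property 3 with $m=1/|\psi|$ follows from property 2.

Finally, $G$ is an average of compositions of $g$ with uniformly bounded linear maps. Hence $D^2g\ge-C$ implies $D^2G\ge-C'$, which gives property 3 with $m=1$. ∎

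### 2.2 Two properties of the system

For each phase put
$$Q_j=(\Delta+k^2/c_1^2)(\Delta+k^2/c_2^2).$$

**Lemma 1.** *There is a matrix polynomial $S_j(k,\partial)$, homogeneous of degree $4$ in $(k,\partial)$, such that every solution of (1) satisfies*
$$Q_jU=S_j\big((M_j-M)U+F/(ik)\big)\quad\text{in }\Omega.\tag{3}$$
*In any fixed bounded part of $\Omega_j$ one can write*
$$U=V+V_0,\qquad Q_jV=0,\qquad\|V_0\|\le C(1+k)^8\|F\|/k .\tag{4}$$

*Proof.* Let $T=M_j^{-1}\mathcal L$ and $\pi(z)=z(z^2-c_1^2\Delta)(z^2-c_2^2\Delta)$. The symbol of $T$ is diagonalizable, so $\pi(T)=0$. Therefore
$$ik\,c_1^2c_2^2\,Q_j=\pi(T)-\pi(-ik)=\tilde\pi\,(T+ik),$$
with $\tilde\pi$ homogeneous of degree $4$. Since $(T+ik)U=M_j^{-1}(F+ik(M_j-M)U)$, this gives (3).

For (4), extend $F$ by zero and solve $Q_jV_0=S_j(F/(ik))$ in a large ball by two convolutions with truncated Helmholtz fundamental solutions. Each convolution gains two derivatives and has norm at most $C(1+k)^2$. ∎

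When $kh\le1$, solutions of $Q_jV=0$ satisfy the interior estimates $\|\partial^\alpha V\|_{B(x,h)}\le Ch^{-|\alpha|}\|V\|_{B(x,2h)}$. We use these without comment.

The second property is that solutions do not concentrate below the wavelength.

**Lemma 2.** *There are $\alpha,h_0,C>0$ such that, if $h\le\min(h_0,1/k)$ and $E\subset B(x,h)$ is measurable, then*
$$\|U\|_E\le C\big(|E|/h^3\big)^\alpha\|U\|_{B(x,Ch)}+C\|F/k\|_{B(x,Ch)} .\tag{5}$$
*The constants depend only on the bounds for $M$ and on the Lipschitz character of $\Omega$.*

*Proof.* Rescale so that $h=1$ and $k\le1$, and put $\tilde F=F/k=(\tilde F_1,\tilde F_2)$. Then $\mathcal LU=k(\tilde F-iMU)$. By Hölder's inequality it suffices to split $U$, on the unit ball, into two parts. One must be bounded in $L^p$, for some $p>2$, by $C(\|U\|+\|\tilde F\|)$. The other must be bounded in $L^2$ by $C\|\tilde F\|$.

We use the higher integrability theorem for $\operatorname{div}(\mathbf a\nabla u)=\operatorname{div}g_1+g_0$ with bounded measurable elliptic coefficients [14]. It states that, for some $p>2$, the local $L^p$ norm of $\nabla u$ is bounded by $C(\|\nabla u\|_2+\|g_1\|_6+\|g_0\|_2)$ on a larger ball. The same holds for $\nabla^su$ in linear elasticity, up to a traction-free Lipschitz boundary, by the Caccioppoli, Korn and Gehring inequalities; see [19].

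*Maxwell.* Near $\partial\Omega$, flatten the boundary by a bi-Lipschitz map and reflect, with tangential $E$ odd and tangential $H$ even. This gives a Maxwell system in a full ball, with bounded and uniformly positive matrix coefficients.

In a ball, write $E=E_0+\nabla u$ with $\|E_0\|_{H^1}\le C\|\operatorname{curl}E\|$. The equations give $\operatorname{div}(\varepsilon E+i\tilde F_1)=0$. Let $u''\in H^1_0$ solve $\operatorname{div}(\varepsilon\nabla u''+i\tilde F_1)=0$, so that $\|\nabla u''\|\le C\|\tilde F\|$. Higher integrability applies to $u-u''$, with $g_1=-\varepsilon E_0\in L^6$. The field $H$ is treated in the same way.

*Elasticity.* Korn's inequality bounds $v$ in $H^1$, hence in $L^6$. Also
$$\sigma=\mathsf C\nabla^s(iv/k)-i\mathsf C\tilde F_2 .$$
On a Lipschitz patch, solve the pure traction problem to find $u''$ such that $\sigma''=\mathsf C\nabla^su''-i\mathsf C\tilde F_2$ has zero divergence and zero traction. Then $\|\sigma''\|\le C\|\tilde F\|$. Higher integrability applies to $\sigma-\sigma''=\mathsf C\nabla^s(iv/k-u'')$, whose divergence is bounded in $L^2$. ∎

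### 2.3 Carleman inequality in one phase

**Proposition 2.** *Let $\psi$ satisfy properties 2 and 3 on an open set where $0<|\psi|\le1$. If $m=1/|\psi|$, assume that $\psi>0$. There are $\Lambda,C$ and $A\ge6$ with the following property. Let $V$ be smooth with compact support in this set, and let $q=f'$ satisfy*
$$q'=\Lambda mq,\qquad q\ge k,\qquad|\psi|q\ge A$$
*on the support of $V$. Then*
$$\big\||\psi|^{-5}e^{f(\psi)}V\big\|\le C\big\||\psi|^{-1}e^{f(\psi)}Q_jV\big\| .\tag{6}$$

*Proof.* Let $b\in\{1,3\}$, let $\kappa$ be $k^2/c_1^2$ or $k^2/c_2^2$, and put
$$\varphi=f(\psi)-b\log|\psi|,\qquad w=e^\varphi V .$$
We show that
$$\|\psi^{-2}w\|\le C\|e^\varphi(\Delta+\kappa)V\| .\tag{7}$$
Applying (7) with $b=3$ and then with $b=1$ gives (6).

Write $e^\varphi(\Delta+\kappa)V=P_1w+P_2w$, where
$$P_1=\Delta+|\nabla\varphi|^2+\kappa,\qquad P_2=-2\nabla\varphi\cdot\nabla-\Delta\varphi .$$
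Integration by parts gives the classical identity
$$2\operatorname{Re}\langle P_1w,P_2w\rangle=\int4D^2\varphi(\nabla w,\nabla\bar w)+\big(4D^2\varphi(\nabla\varphi,\nabla\varphi)-\Delta^2\varphi\big)|w|^2 .$$

We have $\nabla\varphi=(q-b/\psi)\nabla\psi$, and $q/2\le q-b/\psi\le2q$. Moreover,
$$D^2\varphi\ge(\Lambda mq+\psi^{-2})\nabla\psi\otimes\nabla\psi-Cmq,\qquad|\Delta^2\varphi|+|\Delta(mq)|\le C_\Lambda q|\psi|^{-3}.$$
Only the constants marked $C_\Lambda$ depend on $\Lambda$. Hence
$$\begin{aligned}\|P_1w+P_2w\|^2\ge{}&\|P_1w\|^2+c\int(\Lambda mq^3+q^2\psi^{-2})|w|^2\\&-C\int mq\big(|\nabla w|^2+q^2|w|^2\big)-C_\Lambda\int q|\psi|^{-3}|w|^2 .\end{aligned}$$

Pairing $P_1w$ with $mq\,w$ and using $\kappa\le Cq^2$, we get
$$\int mq|\nabla w|^2\le\|P_1w\|\,\|mq\,w\|+C\int mq^3|w|^2+C_\Lambda\int q|\psi|^{-3}|w|^2 .$$
Also $m^2q^2\le mq^3$, since $m\le1/|\psi|\le q$. Choose $\Lambda$ large to absorb the terms in $mq^3$. Then choose $A$ large, so that $q^2\psi^{-2}$ absorbs $C_\Lambda q|\psi|^{-3}$. What remains is at least $c\int\psi^{-4}|w|^2$, which proves (7). ∎

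### 2.4 Proof of Theorem 2

Throughout, $k\ge1$, and $h\le1/k$ is small compared with $r$.

#### 2.4.1 The two sides

On one side of $\Gamma$, write $U=V+V_0$ as in (4), so that $\|V_0\|\le Ch^{-7}\|F\|$. Multiply $V$ by a cut-off function of $|\psi|$ that equals $1$ on $[2h,r]$ and is supported in $(h,2r)$. Its derivatives of order $j\le4$ can be taken $O(h^{-j})$. By (6) and interior estimates,
$$\big\|(h/|\psi|)^5e^fV\big\|_{2h<|\psi|<r}\le Ce^{f_1}\|V\|_{h<|\psi|<2h}+Ce^{f_2}\|V\|_{r<|\psi|<2r}.\tag{8}$$
Here $f_1$ and $f_2$ are the maxima of $f$ on the two sets on the right. The constant does not depend on the size of $q$.

The estimate on the positive side uses no boundary condition. We record it for both choices of $m$.

**Proposition 3.** *Suppose that $\{0<\psi<2r\}$ lies in one phase. For every $s\ge A$,*
$$\|U\|_{3h,r}\le Ce^{-s}\|U\|_{h,2h}+e^{Csh^{-N_0}}\big(\|U\|_{r,2r}+\|F\|\big),\tag{9}$$
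*where $N_0=1$ if $m=1$, and $N_0=\Lambda+1$ otherwise.*

*Proof.* Take $q=sh^{-1}e^{\Lambda\psi}$ if $m=1$, and $q=sh^{-1}(\psi/h)^\Lambda$ otherwise. Normalize by $f(2h)=0$. Then $f_1=0$ and $f_2\le Csh^{-N_0}$. For $\psi\ge3h$ we have $f\ge s(\psi/h-2)$, so $(h/\psi)^5e^f\ge3^{-5}e^s$. Insert this in (8) and add the contribution of $V_0$. ∎

On the negative side, with $m=1$, take $f=f_-$ from (2) and normalize by $f_-(-h)=0$. Then $A/h\le f_-'\le C/h$, and (8) gives
$$\big\|(h/|\psi|)^5e^{f_-}U\big\|_{-r,-2h}\le C\|U\|_{-2h,-h}+Ce^{f_-(-r)}\|U\|_{-2r,-r}+Ch^{-7}\|F\| .\tag{10}$$

#### 2.4.2 The interface

The next statement replaces the computation of the interface terms.

**Proposition 4.** *There is $K>3$ such that, for every $\eta>0$, there is $C_\eta$ independent of $h$ and $k$ with*
$$\|U\|_{-3h,3h}\le\eta\|U\|_{-Kh,Kh}+C_\eta\big(\|U\|_{3h,Kh}+\|F\|\big).\tag{11}$$

*Proof.* Cover $\{|\psi|<3h\}$ by balls $D$ of radius $C_1h$ centred at $h$-separated points of $\Gamma$. Enclose the double of each $D$ in a coordinate cylinder $Z$ of size $C_2h$, chosen so that:

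* $\Gamma\cap Z$ is a Lipschitz graph lying in the middle half of $Z$;
* a ball $B\subset Z$ of radius $h$, in a fixed position near the top, lies in $\{\psi>3h\}$.

The cylinders have bounded overlap and lie in $\{|\psi|<Kh\}$ for some fixed $K$. After rescaling to $h=1$, it therefore suffices to prove
$$\|U\|_D\le\eta\|U\|_Z+C_\eta\big(\|U\|_B+\|F/k\|_Z\big),$$
uniformly for $0<k\le1$ and for graphs with a given Lipschitz constant.

Suppose this fails. Then there are graphs, frequencies $k_n$ and solutions $U_n$ with
$$\|U_n\|_D=1,\qquad\|U_n\|_Z\le1/\eta,\qquad\|U_n\|_B+\|F_n/k_n\|_Z\to0 .$$
Along a subsequence, the graphs converge uniformly to a Lipschitz graph, $k_n\to k\in[0,1]$, and $U_n\rightharpoonup U$ in $L^2(Z)$. The coefficients converge boundedly a.e., so (3) passes to the limit:
$$Q_\pm U=S_\pm\big((M_\pm-M)U\big)\quad\text{in }Z .$$

Above the limit graph, $Q_+U=0$. Thus $U$ is analytic there and vanishes on $B$, so it vanishes above the graph. Consequently $(M_--M)U=0$ in all of $Z$. Hence $Q_-U=0$ in $Z$, and $U=0$ by analyticity. Continuing a solution across an interface in this way is classical; see for instance [1].

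By (4) and interior estimates, $U_n\to0$ strongly on compact subsets off the limit graph. By (5), the norm of $U_n$ on the part of $D$ within distance $t$ of that graph is at most $Ct^\alpha/\eta+o(1)$. Hence $\|U_n\|_D\to0$, a contradiction. ∎

#### 2.4.3 Joining the estimates

Put
$$X=\|U\|_{-3h,3h},\quad Y=\|U\|_{3h,r},\quad Z=\|U\|_{-Kh,-3h},$$
$$\mathcal O=\|U\|_{r,2r}+\|F\|,\quad\mathcal T=\|U\|_{-2r,2r}.$$
The weight in (10) is bounded below on $\{-Kh<\psi<-3h\}$ by a constant independent of $h$ and $s$. Thus (9), (10) and (11) read
$$\begin{aligned}Y&\le Ce^{-s}X+e^{Cs/h}\mathcal O,\\Z&\le C_K\big(X+e^{f_-(-r)}\mathcal T+h^{-7}\mathcal O\big),\\X&\le\eta(X+Y+Z)+C_\eta(Y+\mathcal O).\end{aligned}$$

First fix $\eta$ with $\eta(1+C_K)\le1/4$. Then fix $s$ with $(1+C_\eta)Ce^{-s}\le1/4$. This is where the large ratio of the slopes is used: it pays for the constant $C_\eta$, whose size we do not know. We obtain
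$$X+Y\le e^{C/h}\mathcal O+Ce^{f_-(-r)}\mathcal T .$$

Insert this in (10). On $\{-r/2<\psi<-2h\}$ the weight is at least $h^5e^{f_-(-r/2)}$, and
$$f_-(-r/2)-f_-(-r)\ge Ar/(2h).$$
Therefore
$$\|U\|_{-r/2,r}\le e^{C/h}\mathcal O+Ch^{-5}e^{-Ar/(2h)}\mathcal T .$$
Taking $h=c/\tau$ with $c$ small proves Theorem 2. ∎

## 3. Proof of the resolvent bounds

Let $U$ be outgoing, and put
$$\mathcal N=\|U\|_{B_{10R}},\qquad E_\infty=\{4R<|x|<10R\}.$$
As in [5], we propagate smallness inward from $E_\infty$ and control $E_\infty$ by the radiated energy. The first goal is
$$\mathcal N\le e^{Ck^N}\big(\|U\|_{E_\infty}+\|F\|\big),\tag{12}$$
with $N=1$ in case (a).

Write $E\Rightarrow_NE'$ if there is $C$ such that, for all $k\ge1$, all $\tau\ge Ck$ and all solutions,
$$\|U\|_{E'}\le e^{C\tau^N}\big(\|U\|_E+\|F\|\big)+e^{-\tau}\mathcal N .$$
This relation is preserved under finite unions on the right. Also, $E\Rightarrow_NE'$ and $E'\Rightarrow_{N'}E''$ imply $E\Rightarrow_{NN'}E''$. To see this, use the second inequality with parameter $2\tau$ and the first with a large multiple of $\tau^{N'}$.

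### 3.1 Inside a phase and near its boundary

Let $a\le1$, and suppose that $B(x_0,2a)$ lies in one phase and in $B_{10R}$. Apply Theorem 2 with $M_+=M_-$, $\psi=\frac43a-|x-x_0|$ and $r=a/3$. This gives
$$B(x_0,a)\Rightarrow_1B(x_0,3a/2).$$
By a finite chain of balls, $B\Rightarrow_1E$ for every ball $B$ and every compact set $E$ contained in $\Omega_j\cap B_{10R}$.

Next, let $\psi$ be a level function for a component of $\partial\Omega_j$, positive in $\Omega_j$. Given $\eta>0$, we claim that
$$\|U\|_{0,r}\le\eta\mathcal N+e^{C_\eta k^{N_0}}\big(\|U\|_{r,2r}+\|F\|\big).\tag{13}$$
Take $h=\theta/k$ and sum (5) over a covering by balls of radius comparable to $1/k$. This gives
$$\|U\|_{0,3h}\le C\theta^\alpha\mathcal N+C\|F\| .$$
Choose $\theta$ small, and then use (9) with a large fixed $s$. This proves (13).

### 3.2 Semiconvex interfaces

In case (a), each surface has a phase on its outer side, because $\Omega$ is connected. We proceed from the outermost surfaces inward.

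By Section 3.1, $E_\infty\Rightarrow_1E$ for all compact $E\subset\Omega_0\cap B_{10R}$. Suppose the same is known for the phase outside an interface. Theorem 2 then extends it to a neighbourhood of that interface, which contains a ball of the inner phase. Section 3.1 extends it to all compact subsets of the inner phase.

The set $\Omega\cap B_{10R}$ is covered by $E_\infty$, finitely many of these sets, and the collars of the components of $\partial\Omega$. On those collars (13) holds with $N_0=1$. Taking $\eta$ small and $\tau$ a large multiple of $k$, we absorb all the terms in $\mathcal N$ and obtain (12) with $N=1$.

### 3.3 Lipschitz interfaces

In case (b), Proposition 3 still applies on either side of each surface, with a polynomial loss. That loss allows us to cross an interface at a single place, with a smooth weight.

**Proposition 5.** *Suppose that a point of $\partial\Omega_+\cap\partial\Omega_-$ has a neighbourhood in $\Omega$ meeting only the two phases $\Omega_\pm$. Then $E\Rightarrow_NB'$ for some $N$, some compact $E\subset\Omega_+\cap B_{10R}$ and some ball $B'\subset\Omega_-$.*

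*Proof.* Let $\delta$ be the distance to $\partial\Omega_+$. Choose $x_0\in\Omega_+$ close to the given point, and put $a=\frac23\delta(x_0)$. Then $B(x_0,5a)$ meets only $\Omega_\pm$, and $B(x_0,2a)$ contains a ball $B'\subset\Omega_-$.

We use Proposition 2 with $\psi=5a-|x-x_0|$, $m=1$ and $q=se^{\Lambda\psi}$, where $s\ge Ck$ is large. Normalize $W=e^{f(\psi)}$ so that $W=1$ when $|x-x_0|=2a$. Then:

* $W\ge1$ on $B'$ and $W\le e^{Cs}$ throughout;
* $W\le e^{-cs}$ for $|x-x_0|\ge3a$;
* $W$ varies by a bounded factor on balls of radius $1/s$.

Let $D=\{\frac34a<|x-x_0|<3a\}$ and $D'=\{\frac12a<|x-x_0|<\frac72a\}$. With $\alpha$ from Lemma 2, put $t_0=s^{-1-5/\alpha}$ and
$$E_s=\Omega_+\cap B(x_0,4a)\cap\{\delta\ge t_0\},$$
$$X=\|WU\|_D,\qquad Y=e^{C's}\big(\|U\|_{E_s}+\|F\|\big)+e^{-cs}\mathcal N,$$
where $C'$ is large. The norm of $WU$ on $\{\frac14a<|x-x_0|<4a\}$ is at most $X+Y$. Summing (5) over balls of radius $1/s$ therefore gives
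$$\|WU\|_{D'\cap\{\delta<t\}}\le C(st)^\alpha X+CY\qquad(0<t\le1/s).\tag{14}$$

Let $\tilde U$ be the mollification of $U$ at scale $\theta^2/s$, with $\theta$ small. Where $\delta<2\theta/s$, we bound $U-\tilde U$ by (14). Elsewhere we use (4) and the interior gradient estimate on balls of radius $\theta/s$. This yields
$$\|W(U-\tilde U)\|_D\le C(\theta^\alpha+\theta)X+CY .$$
Fix $\theta$ so that the coefficient of $X$ is at most $1/4$.

Mollification commutes with the constant coefficient operators in (3). Hence $Q_-\tilde U=S_-\tilde G$, where $\tilde G$ is the mollification of
$$G=(M_--M)U+F/(ik).$$
The first term of $G$ is supported in $\overline{\Omega}_+$. By (14) with $t=t_0$,
$$\|WG\|_{D'}\le Cs^{-5}X+CY .$$

Apply (6) to $\chi\tilde U$, where $\chi=1$ on $D$ and $\chi$ has compact support in $D'$. The commutator terms are bounded by $Cs^3Y$, so
$$\|W\tilde U\|_D\le Cs^4\big(\|WG\|_{D'}+Y\big)\le Cs^{-1}X+Cs^4Y .$$
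For large $s$ we conclude that $\|U\|_{B'}\le X\le Cs^4Y$.

It remains to estimate $\|U\|_{E_s}$. Use (9) in $\Omega_+$, with $h$ a small multiple of $t_0$ and with parameter $C''s$. For any $C''$, this gives a compact $E\subset\Omega_+$ independent of $s$ and an exponent $N$ such that
$$\|U\|_{E_s}\le Ce^{-C''s}\mathcal N+e^{Cs^N}\big(\|U\|_E+\|F\|\big).$$
Take $C''>C'+c$, and let $s$ be a large multiple of $\tau$. ∎

Call a phase *reached* if each of its compact subsets $E\subset B_{10R}$ satisfies $E_\infty\Rightarrow_NE$ for some $N$. The phase $\Omega_0$ is reached.

Suppose that some phase is not reached. Since $\Omega$ is connected, the union of the reached phases has positive perimeter in $\Omega$. At almost every point of its reduced boundary, each phase that touches the point has density $1/2$. Exactly two phases therefore touch such a point, one reached and one not. Proposition 5 and Section 3.1 then give a contradiction.

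All phases are thus reached. Applying (13) along the boundary of each phase, and absorbing the terms in $\mathcal N$ as in Section 3.2, we obtain (12).

### 3.4 The far field

The following is a form of the standard estimate of the near field by the far field; compare [10, 5].

**Lemma 3.** *For $\tau\ge Ck$,*
$$\|U\|_{E_\infty}\le e^{C\tau\log(2+\tau/k)}\big(\|F\|\,\mathcal N\big)^{1/2}+e^{-\tau}\mathcal N .\tag{15}$$

*Proof.* The far-field patterns satisfy $\mathcal L(\omega)U_c^\infty=-cM_0U_c^\infty$. In particular they are $M_0$-orthogonal for different speeds. Green's formula and the boundary condition give
$$\sum_cc\int_{S^2}M_0U_c^\infty\cdot\overline{U_c^\infty}=-2\operatorname{Re}\int F\cdot\bar U\le2\|F\|\,\mathcal N .$$

If there are two speeds $c\ne c'$, then $U_c$ is a multiple of $k^{-2}(\Delta+k^2/c'^2)U$. In all cases, interior estimates provide a radius $R_1\in(R,2R)$ on whose sphere each $U_c$ has norm at most $C\mathcal N$.

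Let $w$ be a component of $U_c$, and let $\kappa=k/c$. Expand $w$ in spherical harmonics and use the formula for the modulus of the spherical Hankel functions [15, §10.49]. This gives
$$I(t):=t^2\int_{S^2}|w(t\omega)|^2\,d\omega=\sum_\ell b_\ell\sum_{j=0}^\ell a_{\ell j}(R_1/t)^{2j},$$
where $b_\ell\ge0$, $\sum b_\ell=\|w^\infty\|^2$, $a_{\ell0}=1$, and
$$\frac{a_{\ell,j+1}}{a_{\ell j}}=\frac{2j+1}{2j+2}\cdot\frac{(\ell+j+1)(\ell-j)}{(\kappa R_1)^2}.$$

Fix an integer $n\ge\kappa R_1$, and let $t\ge2R_1$.

* If $\ell\le4n$, the inner sum is at most $e^{Cn\log(2+n/k)}$.
* If $\ell>4n$ and $j\ge n$, then $(R_1/t)^{2j}\le4^{-n}$.
* If $\ell>4n$ and $j<n$, then $a_{\ell j}\le4^{-n}a_{\ell,j+n}$, because the ratio above is at least $4$ for all indices below $2n$.

Hence
$$I(t)\le e^{Cn\log(2+n/k)}\|w^\infty\|^2+2\cdot4^{-n}I(R_1).$$
Integrate over $4R<t<10R$ and take $n$ comparable to $\tau$. ∎

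### 3.5 End of the proofs

*Proof of Theorem 1.* Insert (15) in (12), with $\tau$ a large multiple of $k^N$, and absorb the last term. This gives
$$\mathcal N\le e^{Ck^N\log(2+k^{N-1})}\Big(\big(\|F\|\,\mathcal N\big)^{1/2}+\|F\|\Big).$$
For $N=1$ this proves (a). In general it proves (b), after increasing $N$ by one. ∎

*Proof of Corollary 1.* Theorem 1 implies uniqueness of outgoing solutions for $k\ge1$. By the limiting absorption principle [16], $(\mathcal A-k-i0)^{-1}(iM^{-1}F)$ is then the outgoing solution of (1). Negative frequencies follow by complex conjugation.

By Stone's formula, for every interval $I\subset\{1\le|k|\le\lambda\}$,
$$\|1_{B_R}1_I(\mathcal A)\|^2\le|I|\,e^{C\lambda^N}.$$
Kato's smoothness criterion [17, Theorem XIII.25] turns this into
$$\int_{\mathbb R}\big\|e^{-it\mathcal A}1_{[-\lambda,\lambda]}(\mathcal A)U_0\big\|^2_{B_R}\,dt\le e^{C\lambda^N}\|U_0\|^2 .$$
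The remaining part of $U_0$ has norm at most $C\lambda^{-1}\|\mathcal AU_0\|$. For large $T$, choose $\lambda$ with $C\lambda^N=\frac12\log T$. For bounded $T$ the claim follows from conservation of energy. ∎
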